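\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Wr}{\operatorname{Wr}}

\begin{document}

\title[Semi-positive line bundles of numerical dimension one]
{On the structure of semi-positive line bundles of numerical dimension one}
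\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for smooth semi-positive metrics on line bundles, and for smooth semi-positive forms in real $(1,1)$-classes, of numerical dimension one on a projective manifold. Either the class has two such representatives with disjoint supports, or it contains only one closed positive current. In the latter case, the form is induced by a metric of constant curvature, as in Mumford's example, or its potential satisfies an algebraic Hamilton--Jacobi system. As an application, no irrational ray of nef divisor classes of square zero on a projective K3 surface is semi-positive.
\end{abstract}

\maketitle

\section{Introduction}

A nef line bundle $L$ need not be \emph{semi-positive}, that is, it need not carry a smooth Hermitian metric with semi-positive curvature. The first example \cite[1.7]{DPS} has numerical dimension one. Koike \cite{K1} explained it by Ueda theory \cite{U}: if $C$ is a smooth curve of finite type on a surface with $(C^2)=0$, then the canonical singular metric of $\mathcal{O}(C)$ has minimal singularities. On the positive side, Brunella \cite{Br} and Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} proved semi-positivity for anticanonical curves. All these arguments take place near a curve. They give no information when the class contains no effective divisor, as for a strictly nef line bundle of square zero on a surface.

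In this paper we describe what semi-positivity forces in numerical dimension one, with no effectivity assumption. Let $X$ be a connected projective manifold of dimension $n\geq 2$. Let $\alpha\in H^{1,1}(X,\R)$ be of \emph{numerical dimension one}, i.e.\ $\alpha\neq0$ and $\alpha^2=0$, and let $\theta\in\alpha$ be a smooth semi-positive form. Then $\theta\wedge\theta=0$. On the open set $U:=\{\theta\neq 0\}$, the kernel of $\theta$ defines a smooth foliation $\F$ by complex hypersurfaces, the \emph{Monge--Amp\`ere foliation} \cite{BK}. It need not be holomorphic, and $U$ need not be dense.

When $\alpha$ contains a second smooth semi-positive form, the situation is described by Koike \cite{K2}: the class comes from a fibration over a curve or from a family of compact Levi-flat level sets of a pluriharmonic function. His proof starts from the difference of the two potentials. We treat the remaining case, for which we know of no earlier structure theorem.

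The class $\alpha$ is called \emph{rigid} if it contains only one closed positive current. Write $\theta=dd^c\varphi$ locally. By gluing the cotangent bundles of the charts with the translations $\partial(\varphi-\varphi')$, we obtain an algebraic affine bundle $W\to X$, of total dimension $2n$. The forms $\partial\varphi$ define a smooth section $s\colon X\to W$. If $\theta$ is the curvature of a metric on $L$, then $W$ is the bundle of connections on $L$ and $s$ is the Chern connection.

\begin{theorem}\label{main}
Let $X$, $\alpha$ and $\theta$ be as above. Then exactly one of the following holds.

{\rm (I)} $\F$ is holomorphic, and $\alpha$ contains two smooth semi-positive forms with disjoint supports.

{\rm (II)} $\F$ is holomorphic, $\alpha$ is rigid, and the pull-back of $\theta$ to the universal cover $\widetilde X$ is $\Phi^*\omega_M$. Here $M$ is $\mathbb{P}^1$, $\C$ or the disc, $\omega_M$ is a complete metric of constant curvature, and $\Phi\colon\widetilde X\to M$ is a holomorphic map, equivariant for an isometric action of $\pi_1(X)$ on $M$ with dense orbits.

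{\rm (III)} $\F$ is not holomorphic, $\alpha$ is rigid, and the Zariski closure of $s(U)$ in $W$ has dimension $n+1$. There are an integer $d\geq2$, a rational section $\xi_0$ of $W$, rational $1$-forms $\xi_1,\dots,\xi_d$ on $X$ with $\xi_d\ne0$, a Zariski open set $X^\circ\neq\emptyset$, and a smooth function $t$ on $U\cap X^\circ$ such that
\begin{equation}\label{HJ}
\partial\varphi=\xi_0+t\,\xi_1+\cdots+t^d\,\xi_d .
\end{equation}
The saturated line subsheaf $\G\subset\Omega^1_X$ generated by $\xi_d$ satisfies $c_1(\G)\cdot\alpha\cdot\{\omega\}^{n-2}>0$ for every K\"ahler form $\omega$.
\end{theorem}

Case (I) is the one to which \cite{K2} applies. If $\alpha=c_1(L)$ in Case (II) or (III), every singular Hermitian metric of $L$ with semi-positive curvature is a constant multiple of the given smooth one. Eliminating $t$ from \eqref{HJ} gives algebraic Hamilton--Jacobi equations for $\varphi$, although $\varphi$ was only assumed to be $C^\infty$. Thus a semi-positive rigid class is always accounted for by a representation of $\pi_1(X)$ or by an algebraic subsheaf of $\Omega^1_X$. This gives an obstruction to semi-positivity which needs no curve.

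\begin{corollary}\label{cor:K3}
Let $X$ be a projective manifold with finite fundamental group and nef anticanonical bundle. Then every semi-positive class $\alpha\in{\rm NS}(X)_\R$ of numerical dimension one is a real multiple of a rational class. In particular, a nef $\R$-divisor class on a projective K3 surface is semi-positive if and only if it is big or a real multiple of a rational class.
\end{corollary}

For K3 surfaces, the ``if'' part is proved by Filip and Tosatti \cite{FT}. Using a theorem of Cantat and Dupont \cite{CD}, they also showed that certain eigenclasses of automorphisms are not semi-positive. Corollary \ref{cor:K3} covers every irrational isotropic ray, whether or not $X$ has automorphisms.

\begin{corollary}\label{cor:fib}
Let $p\colon X\to C$ be a fibration of a smooth projective surface whose general fiber has genus at least two. Assume that a class $\alpha$ with $\alpha^2=0$ contains a smooth semi-positive form which is positive along one smooth fiber. Then $p$ is isotrivial.
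\end{corollary}

Fiberwise positive forms of this kind define the Poisson--K\"ahler fibrations of Wan and Wang \cite{WW}, who ask which fibrations admit them. They also arise from the smooth critical points of the energy studied by Zhang \cite{Z}.

All three cases of Theorem \ref{main} occur.

\begin{example}\label{eg}\ \\
\indent
(1) The class of a fiber of a fibration over a curve belongs to Case (I). So does the anticanonical class of the blow-up of $\mathbb{P}^2$ at nine points of a smooth cubic: it is semi-positive by \cite{CFSTZ}, and it is not rigid since it also contains a curve.

(2) Mumford's strictly nef line bundle is $\mathcal{O}(1)$ on the projectivization of a general unitary flat bundle of rank two over a curve of genus at least two. The curvature of its natural metric (see \cite[\S4]{K1}) is pulled back from the round sphere. It belongs to Case (II).

(3) Let $\mathfrak{o}\subset M_2(\R)$ be an order in an indefinite quaternion division algebra over $\Q$, and $\Gamma$ a torsion-free subgroup of finite index in its group of units of norm one. The abelian surfaces $\C^2/\mathfrak{o}\binom{z}{1}$, ${\rm Im}\,z>0$, form a family over a compact curve with fundamental group $\Gamma$. Its total space $X$ is a projective threefold \cite{Ku}. Let $w$ be the first coordinate of $\C^2$, and put $\varphi=({\rm Im}\,w)^2/{\rm Im}\,z$. The form $dd^c\varphi$ is invariant under ${\rm SL}_2(\R)\ltimes\R^2$ (it is the Betti form, cf.\ \cite{M}), so it descends to $X$. With $t={\rm Im}\,w/{\rm Im}\,z$ we have
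\[
\partial\varphi=-i\,t\,dw+\tfrac{i}{2}\,t^2\,dz .
\]
The leaves are given by $w=az+b$ with $a,b\in\R$, and their slope $t$ is not holomorphic. Thus $X$, and a general hyperplane section of $X$, belong to Case (III).
\end{example}

We do not know whether every form in Case (III) is locally a pull-back of the one in Example \ref{eg} (3), or even whether $d=2$ always holds.

Most of the work concerns Case (III). Bedford and Burns \cite{BB, Bur} observed that the non-holomorphicity of $\F$ makes its normal bundle negative along the leaves. We show that this negativity forces the Wronskians of the anti-holomorphic derivatives of $s$ to vanish. This is in the spirit of the algebraicity theorems of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bo}, and the use of $W$ for the Monge--Amp\`ere equation goes back to Semmes \cite{Se}. The resulting equations are at first defined only on an open subset of $U$. We prove that they are algebraic by Siegel's method \cite{Sie}, with the rigidity of $\alpha$ taking the place of compactness.

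In \S2, we set up integration by parts along the leaves. In \S3, we relate rigidity to ergodicity and treat holomorphic $\F$. In \S4, we prove the algebraicity in Case (III). In \S5, we obtain \eqref{HJ} and finish the proof of Theorem \ref{main}. The corollaries are deduced in \S6.

\section{Analysis along the leaves of a Monge--Amp\`ere foliation}

In this section and the next, $(X,\omega)$ may be any connected compact K\"ahler manifold of dimension $n\geq2$, and $\theta\neq0$ is a smooth closed semi-positive $(1,1)$-form with $\theta^2=0$. We use $dd^c=\frac{i}{2\pi}\partial\db$ and put
\[
T:=\theta\wedge\omega^{n-2},\qquad \mu:=\omega\wedge T=\rho\,\omega^n,\qquad \deg E:=\int_Xc_1(E)\wedge T .
\]
The smooth function $\rho\geq 0$ is comparable to $|\theta|$, and $U=\{\rho>0\}$. The letter $C$ denotes various positive constants.

Fix finitely many coordinate balls covering $X$, each relatively compact in a larger ball on which $\theta=dd^c\varphi$. Near any point of $U$ we can name the coordinates $(z_1,\dots,z_{n-1},w)$ so that $\lambda:=\varphi_{w\bar w}$ satisfies $C^{-1}\rho\leq\lambda\leq C\rho$. We always do so. Put
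\[
p_j:=-\varphi_{z_j\bar w}/\lambda,\qquad V_j:=\partial_{z_j}+p_j\partial_w,\qquad a_j:=\partial_{\bar w}p_j .
\]
Then $\theta=\frac{i}{2\pi}\lambda\,\vartheta\wedge\overline\vartheta$ with $\vartheta=dw-\sum p_jdz_j$. The $z_j$ are coordinates on the leaves, and the $V_j$ are the corresponding vector fields. A function or section is \emph{leafwise holomorphic} if it is smooth on (an open subset of) $U$ and holomorphic on the leaves.

We recall the local formulas of \cite{BK, BB}. Since $V_j$ lies in the kernel of $\theta$, the functions $\varphi_{z_j}$ and $\varphi_w$ are leafwise holomorphic. So are the $p_j$, because $[V_j,\overline V_k]=0$. Applying $\partial_w$ to $V_j\varphi_{\bar w}=0$ and to $\overline V_kp_j=0$, we get
\begin{equation}\label{twist}
V_j\log\lambda=-\partial_wp_j,\qquad \overline V_kV_j\log\lambda=a_j\overline{a_k}.
\end{equation}

Define the Laplacian $\Delta$ on the leaves by $dd^cv\wedge\omega^{n-2}=(\Delta v)\,\omega^{n-1}$. The normal bundle $N=T_X/T_\F$ is a smooth line bundle on $U$, holomorphic along the leaves. We give it the metric defined by $\theta$, normalized by $|\partial_w|^2=\lambda$. By \eqref{twist},
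\[
\tau:=\Delta\log\lambda
\]
is a globally defined non-negative function on $U$. It vanishes identically if and only if all the $a_j$ do, that is, if and only if $\F$ is holomorphic.

Let $E$ be a Hermitian holomorphic vector bundle on $X$, and $\sigma$ a leafwise holomorphic section of $E\otimes N^k$. On each leaf where $\sigma\not\equiv0$ we have
\begin{equation}\label{PL}
\Delta\log|\sigma|^2\geq k\tau-C_E ,
\end{equation}
where $C_E$ is a fixed multiple of the sup norm of the curvature of $E$. If $E$ is a line bundle, we may replace $C_E$ by the function $c_1(E)\wedge T/\mu$, where $c_1(E)$ is the Chern form. Since $\rho$ is a constant multiple of $|\vartheta\otimes\partial_w|^2$, a special case is
\begin{equation}\label{logrho}
\Delta\log\rho\geq\tau-C .
\end{equation}

In a flow box, $\theta$ is the pull-back of an area form on a transversal disc. Hence integration against $T$ is integration against $\omega^{n-2}$ on the plaques, followed by integration over the disc. For a measurable function $v$ we write $\Delta v\geq b$ if, on almost every plaque, $v$ is locally integrable and satisfies this inequality as a distribution. For $v,b\in L^1_{\rm loc}(U)$ this is equivalent to $dd^cv\wedge T\geq b\mu$ on $U$, by Fubini's theorem.

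\begin{definition}
A measurable function on $U$ is \emph{basic} if it is essentially constant on almost every plaque. We say that $\F$ is \emph{ergodic} if every basic function is constant almost everywhere on $U$.
\end{definition}

The set $X\setminus U$ may be large, but it produces no boundary terms.

\begin{lemma}\label{stokes}
{\rm (1)} Let $b$ be smooth on $U$ and $\mu$-integrable. If $\Delta v\geq b$ and $\max(v,0)\in L^1(U,\omega^n)$, then $\int_Ub\,d\mu\leq0$.

{\rm (2)} A bounded function $v$ with $\Delta v\geq0$ is basic.

{\rm (3)} The functions $\Delta\log\rho$ and $\tau$ are $\mu$-integrable, and $\int_U\Delta\log\rho\,d\mu=0$.
\end{lemma}

\begin{proof}
As $\rho$ is non-negative and of class $C^2$, we have $|d\rho|^2\leq C\rho$. Let $\chi_\ve=\chi(\rho/\ve)$, where $\chi$ is a smooth function which increases from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. The derivatives of $\chi_\ve$ are supported in $\Sigma_\ve=\{\ve\leq\rho\leq2\ve\}$, and
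\[
|d\chi_\ve|^2+|dd^c\chi_\ve|\leq C/\ve,\qquad |T|\leq C\ve\quad\text{on }\Sigma_\ve .
\]
The volume of $\Sigma_\ve$ tends to $0$. Therefore
\begin{equation}\label{cut}
\lim_{\ve\to0}\int_U u\,dd^c\chi_\ve\wedge T=0\qquad\text{for every }u\in L^1(U,\omega^n).
\end{equation}

(1) The function $v_j=\log(e^v+e^{-j})$ is in $L^1(U,\omega^n)$, and $\Delta v_j\geq e^{v-v_j}b$ by convexity. Testing against $\chi_\ve$ and using \eqref{cut}, we get $\int e^{v-v_j}b\,d\mu\leq0$. Let $j\to\infty$.

(2) By \eqref{cut}, the positive measures $dd^cv\wedge T$ and $dd^ce^v\wedge T$ on $U$ vanish. So $v$ and $e^v$ are both harmonic on almost every plaque, and $v$ is constant there.

(3) The form $dd^c\log\rho\wedge T$ is bounded. Its integral against $\chi_\ve$ equals $-\int d\chi_\ve\wedge d^c\log\rho\wedge T=O({\rm vol}\,\Sigma_\ve)$. The integrability of $\tau$ follows from \eqref{logrho}.
\end{proof}

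We use the Hodge index theorem in the following form: for the pairing $\int\beta\wedge\beta'\wedge\omega^{n-2}$ on $H^{1,1}(X,\R)$, two orthogonal isotropic classes are proportional.

\begin{lemma}\label{potential}
Let $f$ be a bounded real basic function with $\mu$-mean $c$. Then $f\theta=c\theta+dd^c\psi$ on $X$, for a real function $\psi\in\bigcap_{p<\infty}W^{2,p}(X)\subset C^1(X)$ which is constant on the leaves.
\end{lemma}

\begin{proof}
The form $f\theta$ is closed on $U$, and $d(\chi_\ve f\theta)=f\,d\chi_\ve\wedge\theta\to0$. So it is closed on $X$. It has bounded coefficients, and $(f\theta)^2=f\theta\wedge\theta=0$. Its class is therefore proportional to $\alpha=\{\theta\}$, and the factor is $c$. The $\partial\db$-lemma and elliptic regularity give $\psi$. Since $dd^c\psi\wedge T=0$, Lemma \ref{stokes} (2) shows that $\psi$ is basic.
\end{proof}

\section{Ergodicity and the holomorphic case}

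The link between rigidity and the constancy of potentials on leaves appears in \cite{K2} for smooth potentials and in \cite{SSV} for linear foliations of tori. In our setting it takes the following form.

\begin{proposition}\label{ergodic}
{\rm (1)} If $\F$ is ergodic, then $\alpha$ is rigid.

{\rm (2)} If $\F$ is not holomorphic, then it is ergodic.

{\rm (3)} If $\F$ is not ergodic, then $\alpha$ contains two smooth semi-positive forms with disjoint supports.
\end{proposition}

\begin{proof}
(1) Let $\theta+dd^c\psi\geq0$. Each function $\max(\psi,-j)$ is bounded and $\theta$-plurisubharmonic, so it is basic by Lemma \ref{stokes} (2). Hence $\psi$ is constant almost everywhere on $U$. The positive currents $\theta+dd^c\psi$ and $\theta$ agree on $U$ and have the same total mass. As $\theta$ has no mass outside $U$, they are equal.

(2) Let $f$ be a basic function with values in $\{0,1\}$, and take $c$ and $\psi$ from Lemma \ref{potential}. We have $V_j\psi=0$ and $V_j\psi_{\bar w}=(f-c)V_j\varphi_{\bar w}=0$. Hence
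\[
0=\partial_{\bar w}(V_j\psi)=a_j\psi_w .
\]
So $d\psi=0$ on the non-empty open set $\{\tau>0\}$, and $f=c$ almost everywhere on this set. Thus the mean $c$ is $0$ or $1$, and $f$ is constant almost everywhere.

(3) Lemma \ref{potential}, applied to a non-constant $f$, gives a function $\psi$ which is not constant on $U$. Choose $a<b$ such that both $\{\psi<a\}$ and $\{\psi>b\}$ meet $U$. Let $f_-$ and $f_+$ be the indicator functions of these two sets, rescaled to have $\mu$-mean $1$. By Lemma \ref{potential}, the forms $f_\pm\theta$ represent $\alpha$, and $(f_--f_+)\theta=dd^ch$ with $h$ constant on the leaves. Since $\partial h\wedge\theta=\partial\psi\wedge\theta=0$, the form $\partial h\wedge\partial\psi$ is $\db$-closed. It is a $\partial$-exact holomorphic form on a compact K\"ahler manifold, so
\begin{equation}\label{wedge}
\partial h\wedge\partial\psi=0\quad\text{on }X.
\end{equation}

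The function $h$ is pluriharmonic on $\{a<\psi<b\}$. Let $S$ be the union of the components of this open set on which $h$ is not constant. Then $\psi(S)$ meets every open interval $J\subset(a,b)$. Indeed, otherwise $dh=0$ on $\psi^{-1}(J)$. For a smooth function $\chi$ equal to $1$ to the left of $J$ and to $0$ to its right, we would get
\[
\mu(X)=\int\chi(\psi)\,dd^ch\wedge\omega^{n-1}=-\int\chi'(\psi)\,d\psi\wedge d^ch\wedge\omega^{n-1}=0 .
\]

On $S$ write locally $h={\rm Re}\,F$, where $F$ is holomorphic and unique up to an additive constant. Near a general point of any fiber of $F$, we have $F={\rm const}+w^k$ for some coordinate $w$. So \eqref{wedge} and continuity show that $\psi$ is locally constant on all fibers of $F$, and hence on the analytic set $S\cap\{dh=0\}$. Consequently there is an interval $[a',b']\subset(a,b)$ such that $dh\neq0$ on the compact set $Q=S\cap\psi^{-1}[a',b']$.

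Near $Q$ we have locally $\psi=g\circ F$. Convolving the functions $g$ with one fixed mollifier of small support on $\C$, we get a smooth function $\psi'$ near $Q$. It is locally a function of $F$, and it is as close to $\psi$ as we wish. Let $\chi_1,\chi_2\geq0$ be non-zero smooth functions with disjoint compact supports in $(a',b')$. If $\psi'$ is close enough to $\psi$, the forms
\[
\chi_j(\psi')\,i\,\partial h\wedge\db h\qquad(j=1,2)
\]
on $Q$ extend by zero to non-zero smooth closed semi-positive forms on $X$. They have square zero, and their supports are disjoint from each other and from that of $f_-\theta$. By the Hodge index theorem, their classes are positive multiples of $\alpha$.
\end{proof}

For singular holomorphic foliations with pseudo-effective conormal bundle, transverse metrics of constant curvature were constructed by Touzet \cite{T}. Here the transverse metric is given, and the problem is that $\F$ is defined only on $U$.

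\begin{proposition}\label{homog}
If $\F$ is holomorphic and ergodic, then $\theta$ has the form described in Theorem \ref{main} {\rm (II)}.
\end{proposition}

\begin{proof}
Locally on $U$ we have $\theta=\frac{i}{2\pi}\ell(F)\,dF\wedge d\overline F$, with $F$ a holomorphic submersion and $\ell>0$ smooth. The equation $dd^c\log\ell(F)=-\kappa\theta$ defines a smooth basic function $\kappa$ on $U$. By ergodicity it is a constant. Thus $\ell(F)e^{\kappa\varphi}=|e^u|^2$ locally with $u$ holomorphic, and the holomorphic form $\eta=e^udF$ satisfies
\begin{equation}\label{eta}
e^{\kappa\varphi}\theta=\tfrac{i}{2\pi}\,\eta\wedge\overline\eta,\qquad d\eta=\kappa\,\partial\varphi\wedge\eta .
\end{equation}
The first equation determines a holomorphic $\eta$ up to a constant of modulus one.

Let $B$ be a coordinate ball meeting $U$, with coordinates $x_1,\dots,x_n$. We claim that such an $\eta$ exists on all of $B$. The function $q_j=e^{\kappa\varphi}\varphi_{x_j\bar x_j}\geq0$ is smooth, and $\log q_j$ is pluriharmonic where it is finite. If $q_j\not\equiv0$, then $\log q_j$ is plurisubharmonic on $B$. At a zero $y$ of $q_j$ we have $q_j\leq C|x-y|^2$, so $dd^c\log q_j$ has Lelong number at least $1$ there. By Siu's theorem \cite{Siu}, the zero set is analytic. The current $dd^c\log q_j$ is supported on it, and is therefore a divisor with positive real coefficients. These coefficients are integers, since $|w|^{2c}$ is smooth only for integral $c$. Hence $q_j=|g_j|^2$ with $g_j$ holomorphic on $B$.

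Consider the indices with $g_j\not\equiv0$. The complement of the zeros of these $g_j$ is a connected subset of $U$, and by \eqref{eta} the functions $e^{\kappa\varphi}\varphi_{x_j\bar x_k}/(g_j\overline{g_k})$ are locally constant on it. After multiplying the $g_j$ by constants of modulus one, the form $\eta=\sum g_jdx_j$ satisfies \eqref{eta} there, and hence on $B$. This proves the claim. It also shows that $X\setminus U$ is a proper analytic subset, so every ball meets $U$.

The smooth forms $\vartheta_B=e^{-\kappa\varphi/2}\eta$ and $\varpi=\frac\kappa2(\partial\varphi-\db\varphi)$ satisfy
\[
d\vartheta_B=\varpi\wedge\vartheta_B,\qquad d\varpi=-\kappa\,\vartheta_B\wedge\overline{\vartheta_B}.
\]
These are the Maurer--Cartan equations of the group $G$ of holomorphic isometries of a simply connected complete surface $(M,\omega_M)$ of constant curvature. They give a map $B\to G$. Its projection $\Phi_B\colon B\to M$ is holomorphic, because $\vartheta_B$ is of type $(1,0)$, and $\Phi_B^*\omega_M=\theta$. Two holomorphic maps with this property on a connected open set differ by an element of $G$. Analytic continuation now gives an equivariant map $\Phi\colon\widetilde X\to M$.

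Let $H\subset G$ be the closure of the image of $\pi_1(X)$, and let $y\in\Phi(\widetilde X)$. The function ${\rm dist}(\Phi(\cdot),Hy)$ descends to a continuous basic function on $X$ which has a zero. So it vanishes identically. The closed orbit $Hy$ thus has an interior point, and $Hy=M$.
\end{proof}

\section{Wronskians and algebraicity in the non-holomorphic case}

In this section and the next, we assume that $\F$ is not holomorphic. Then
\[
0<\tau_0:=\int_U\tau\,d\mu<\infty ,
\]
$\F$ is ergodic, and $\alpha$ is rigid. Ergodicity gives an \emph{identity principle}: a leafwise holomorphic section on $U$ which vanishes on a set of positive measure vanishes identically. Indeed, the union of the leaves on which it vanishes has positive measure, and hence full measure.

\begin{lemma}\label{degree}
Let $E$ be a Hermitian holomorphic vector bundle on $X$, and $\sigma\not\equiv0$ a leafwise holomorphic section of $E\otimes N^k$ on $U$. Assume that $\log^+(\rho^k|\sigma|^2)\in L^1(U,\omega^n)$. Then $k\tau_0\leq C_E\,\mu(X)$. If $E$ is a line bundle, then $k\tau_0\leq\deg E$.
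\end{lemma}

\begin{proof}
Apply Lemma \ref{stokes} (1) and (3) to $v=\log|\sigma|^2+k\log\rho$, using \eqref{PL}.
\end{proof}

The next lemma expresses rigidity quantitatively. Its proof adapts the duality arguments of Buchdahl \cite{Buc} and Lamari \cite{L}.

\begin{lemma}\label{barrier}
Let $\beta\geq0$ be a non-zero smooth function with support in $U$. There is a function $\psi\in L^1(X)$ such that $\psi\leq0$, and $\Delta\psi\geq1$ on $U\setminus{\rm supp}\,\beta$.
\end{lemma}

\begin{proof}
For real $(1,1)$-forms put $\langle g,g'\rangle=\int g\wedge g'\wedge\omega^{n-2}$. Let $\mathcal{K}$ be the space of smooth real $(1,1)$-forms $g$ with $dd^cg\wedge\omega^{n-2}=0$. We claim that there is a constant $C_0$ such that
\begin{equation}\label{dual}
\langle\omega,g\rangle\leq C_0\langle\theta+\beta\omega,g\rangle\qquad\text{for all semi-positive }g\in\mathcal{K}.
\end{equation}
Otherwise there are semi-positive $g_j\in\mathcal{K}$ with $\langle\omega,g_j\rangle=\langle\omega,\theta\rangle$, $\langle\theta,g_j\rangle\to0$ and $\langle\beta\omega,g_j\rangle\to0$. Solve a Laplace equation to make $\gamma_j=g_j-\theta-dd^cf_j$ primitive. The form $dd^cf_j$ lies in $\mathcal{K}$ and is orthogonal to $\mathcal{K}$. Hence, for a constant $c>0$,
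\[
-c\,\|\gamma_j\|_{L^2}^2=\langle\gamma_j,\gamma_j\rangle=\langle g_j-\theta,g_j-\theta\rangle\geq-2\langle g_j,\theta\rangle\longrightarrow0 .
\]
The $g_j$ have bounded mass, and it follows that any weak limit is a closed positive current in $\alpha$. By rigidity it is $\theta$. This contradicts $\langle\beta\omega,\theta\rangle>0$, and proves \eqref{dual}.

Put $\gamma=C_0(\theta+\beta\omega)-\omega$. Every smooth form is dominated by a multiple of $\omega\in\mathcal{K}$. By \eqref{dual} and the M.~Riesz extension theorem, $\langle\gamma,\cdot\rangle|_{\mathcal{K}}$ extends to a linear functional $\ell$ which is non-negative on all smooth semi-positive forms. Such a functional is continuous. The operator $g\mapsto dd^cg\wedge\omega^{n-2}$ maps onto the top-degree forms of integral zero, and the Green operator gives it a continuous right inverse with values in $C^\infty(X)\,\omega$. Since $\ell-\langle\gamma,\cdot\rangle$ vanishes on its kernel, there is a distribution $\psi$ with $\ell=\langle\gamma+dd^c\psi,\cdot\rangle$.

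Testing on $f\omega$ with $f\geq0$, we see that $dd^c\psi\wedge\omega^{n-1}\geq-C\omega^n$. So $\psi$ is integrable and bounded above, and we may assume $\psi\leq0$. Testing on $f\theta$, we get $dd^c\psi\wedge T\geq(1-C_0\beta)\mu$.
\end{proof}

From now on $X$ is projective, and $\K=\C(X)$. For $k\geq 0$, we call a leafwise holomorphic section $\sigma$ of $E\otimes N^k$ on $U$ \emph{tempered} if $\rho^k|\sigma|^2$ is bounded.

\begin{proposition}\label{rational}
Let $A$ be an ample line bundle, and let $\sigma_0,\sigma_1$ be tempered sections of $A\otimes N^k$. Assume that $g=\sigma_1/\sigma_0$ is holomorphic on a non-empty open subset of $\{\sigma_0\neq0\}$. Then $g$ agrees almost everywhere on $U$ with an element of $\K$.
\end{proposition}

\begin{proof}
Take concentric coordinate balls $B_1\Subset B_2\Subset B_3$, relatively compact in that open set, and trivialize $A$ near $\overline{B_3}$. Take $\psi$ from Lemma \ref{barrier} with ${\rm supp}\,\beta\subset B_1$. For $c_0,\dots,c_m\in H^0(X,A^m)$ put
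\[
Q=\sum_{j=0}^mc_j\,\sigma_0^{m-j}\sigma_1^j,\qquad q=\sum_{j=0}^mc_j\,g^j .
\]
Then $Q$ is a tempered section of $A^{2m}\otimes N^{km}$, and $q$ is a holomorphic function on $B_3$. All constants below are independent of $m$ and of the $c_j$.

Suppose that $q\not\equiv0$. The function $v=\log|Q|^2+km\log\rho$ is bounded above on $U$. By \eqref{PL} and \eqref{logrho}, $\Delta v\geq-C_1m$. Put $S=\sup_{B_1}v$ and
\[
u=\max(v+C_1m\psi,\,S).
\]
The function $u$ is bounded, equals $S$ on $B_1$, and satisfies $\Delta u\geq0$ outside ${\rm supp}\,\beta$. So $\Delta u\geq0$ on $U$. By Lemma \ref{stokes} (2) and ergodicity, $u=S$ almost everywhere, that is, $v\leq S-C_1m\psi$. On $B_3$ we have $\bigl|v-\log|q|^2\bigr|\leq Cm$. As $\psi$ is integrable, the sub-mean value inequality gives
\[
\sup_{B_2}\log|q|\leq\sup_{B_1}\log|q|+Cm .
\]
By the Schwarz lemma, $q$ vanishes at the center to order at most $C_2m$.

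Vanishing to a higher order imposes $O(m^n)$ linear conditions on $(c_0,\dots,c_m)$. These tuples form a space whose dimension grows like $m^{n+1}$. So for large $m$ some non-zero tuple has $q\equiv0$, and $g|_{B_3}$ is algebraic over $\K$.

Let $\pi\colon X'\to X$ be a generically finite morphism from a connected projective manifold with function field $\K(g|_{B_3})$. Let $g'$ be the rational function on $X'$ corresponding to the generator. The equation $g'\,\pi^*\sigma_0=\pi^*\sigma_1$ holds on a non-empty open subset of $\{\pi^*\theta\neq0\}$. The Monge--Amp\`ere foliation of $\pi^*\theta$ is again not holomorphic, so the identity principle applies on $X'$, after clearing the denominator of $g'$. The equation therefore holds almost everywhere on $\pi^{-1}(U)$. In particular, $g'$ is constant on a general fiber of $\pi$ over $B_3$. As $g'$ generates the extension, $\pi$ is birational and $g'\in\K$.
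\end{proof}

We now differentiate transversally. Consider the local operator
\[
D:=\lambda^{-1}\partial_{\bar w}.
\]
We have $[\overline V_j,\partial_{\bar w}]=-(\partial_{\bar w}\overline{p_j})\partial_{\bar w}$, so the first formula in \eqref{twist} gives $[\overline V_j,D]=0$. Thus $D$ is a derivation of the ring of leafwise holomorphic functions. It kills holomorphic functions, and $D\varphi_w=1$. For a leafwise holomorphic $f$, the form $\db f$ is a constant multiple of the contraction of $\theta$ with $(Df)\partial_w$. Hence $(Df)\partial_w$ is a section of $N$ which does not depend on the chart.

Let $\PP_m$ be the vector bundle of polynomials of degree at most $m$ on the fibers of $W$. Then $\PP_m={\rm Sym}^m\PP_1$, and $\PP_1$ is an extension of $T_X$ by $\mathcal{O}_X$. Evaluation at $s$ is a section $e_m$ of $\PP_m^*$, smooth on $X$ and leafwise holomorphic on $U$. For $r\geq1$ and $k=r(r-1)/2$, define
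\[
\Wr_{m,r}:=\bigl(e_m\wedge De_m\wedge\dots\wedge D^{r-1}e_m\bigr)\otimes(\partial_w)^{\otimes k}.
\]
A change of chart multiplies the frame $\partial_w$ of $N$ by a leafwise holomorphic unit $u$, and replaces $D$ by $u^{-1}D$ on leafwise holomorphic functions. So $\Wr_{m,r}$ is a global leafwise holomorphic section of $\bigwedge^r\PP_m^*\otimes N^k$ on $U$. It is tempered, because the wedge product equals $\lambda^{-k}\,e_m\wedge\partial_{\bar w}e_m\wedge\dots\wedge\partial_{\bar w}^{r-1}e_m$.

Let $R_m$ be the $\K$-vector space of the functions $P(s)$ on $U$, where $P$ runs over the rational sections of $\PP_m$. By the identity principle, $R=\bigcup_mR_m$ is a domain. Hence the Zariski closure $Z$ of $s(U)$ in $W$ is irreducible, and ${\rm Spec}\,R$ is the generic fiber of $Z\to X$.

\begin{proposition}\label{curve}
We have $\dim_\K R_m=O(m)$, and ${\rm Spec}\,R$ is a geometrically irreducible curve over $\K$. In particular, $\dim Z=n+1$.
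\end{proposition}

\begin{proof}
Let $r=r_m$ be the largest integer with $\Wr_{m,r}\not\equiv0$. For the metric induced from $\PP_1$, the curvature of $\bigwedge^r\PP_m^*$ is bounded by $Cmr$. Lemma \ref{degree} gives
\[
\frac{r(r-1)}{2}\,\tau_0\leq Cmr .
\]
Since $\tau_0>0$, we obtain $r_m=O(m)$.

On the open set $\{\Wr_{m,r}\neq0\}$, which has full measure in $U$, the sections $e_m,\dots,D^{r-1}e_m$ span a subbundle $S_m\subset\PP_m^*$. It is stable under the $\overline V_j$. It is stable under $D$ because $\Wr_{m,r+1}\equiv0$. These vector fields span $T^{0,1}X$, so $S_m$ is a holomorphic subbundle.

Choose an ample $A$ such that $\bigwedge^r\PP_m\otimes A$ is globally generated. Contracting $\Wr_{m,r}$ with its sections gives tempered sections of $A\otimes N^k$, which are Pl\"ucker coordinates of $S_m$. Their ratios are holomorphic, and hence rational by Proposition \ref{rational}. So $S_m$ agrees almost everywhere with an algebraic subbundle defined on a Zariski open set. A meromorphic section $P$ of $\PP_m$ satisfies $P(s)=0$ if and only if it annihilates all the $D^je_m$, that is, annihilates $S_m$. Thus $\dim_\K R_m=r_m$, and $R$ has Krull dimension at most one.

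An element $g$ of the fraction field of $R$ can be written as $P_1(s)/P_0(s)$ with $P_0,P_1\in H^0(X,\PP_m\otimes A)$, for some $m$ and some ample $A$. If $g$ is algebraic over $\K$, it is a continuous root of a separable polynomial on some open set, and so it is holomorphic on some open set. Proposition \ref{rational} with $k=0$ gives $g\in\K$. So $\K$ is algebraically closed in the fraction field. Finally $R\neq\K$, since $s$ is not holomorphic.
\end{proof}

\section{The fibers of $Z$ and proof of Theorem \ref{main}}

We first show that $s$ stays in a smooth branch of $Z$. Let $\widetilde Z$ be the normalization of $Z$.

\begin{lemma}\label{branch}
The section $s|_U$ lifts to a leafwise holomorphic section $\tilde s\colon U\to\widetilde Z$. At every point of $\tilde s(U)$, the variety $\widetilde Z$ is smooth, and $(z,w,\zeta)$ are local coordinates, where $\zeta$ is the $dw$-component on the fibers of $W$.
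\end{lemma}

\begin{proof}
Fix $x_0\in U$. Write $x=(z,w)$, and let $\zeta_j$ be the $dz_j$-component on the fibers. We may assume that $x_0=0$ and $\varphi_w(0)=0$. Since $\lambda(0)\neq0$, the Taylor series of $z,w,\bar z,\varphi_w$ are coordinates of the ring $\C[[x,\bar x]]$. In these coordinates $\overline V_j=\partial/\partial\bar z_j$. Hence the Taylor series of $\varphi_{z_j}$ is $H_j(x,\varphi_w)$ for a unique $H_j\in\C[[x,\zeta]]$.

For large $m$, there are more than $r_m$ monomials of degree at most $m$ in $\zeta$ and $\zeta_j$. So there is a non-zero polynomial $P_j(x,\zeta,\zeta_j)$ in these two variables, with coefficients holomorphic near $0$, such that $P_j(s)=0$. Then $P_j(x,\zeta,H_j)=0$. A formal power series which is algebraic over the ring of convergent series is convergent (see \cite{A}). Thus $H_j$ converges.

Write $P_j=(\zeta_j-H_j)^l\,P_j'$ with $P'_j(x,\zeta,H_j)\neq0$. The smooth function $P_j'(s)$ has a non-zero Taylor series at $0$, so its zero set is nowhere dense near $0$. It follows that $\varphi_{z_j}=H_j(x,\varphi_w)$ near $0$.

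Any holomorphic function vanishing on $s$ vanishes on the graph of $H=(H_j)$, as one sees from Taylor series. So this graph is a smooth germ of dimension $n+1$ contained in $Z$. It is therefore a local irreducible component of $Z$, and it lifts isomorphically to $\widetilde Z$. This gives local lifts of $s$. They agree on overlaps, because $s^{-1}(Z_{\rm reg})$ is dense in $U$ by the identity principle.
\end{proof}

Since $D\varphi_w=1$, we have $D(b\circ\tilde s)=(\partial_\zeta b)\circ\tilde s$ for every local holomorphic function $b$ on $\widetilde Z$. Hence $\mathbf v:=\partial_\zeta\otimes\partial_w$ is a well-defined, nowhere vanishing, leafwise holomorphic section of $\tilde s^*T_{\widetilde Z/X}\otimes N$.

\begin{lemma}\label{taut}
Let $E$ be a line bundle on $X$ and $k\geq1$. Let $\eta\neq0$ be a rational section of $K_{\widetilde Z/X}^k\otimes E$ on $\widetilde Z$. If $\eta$ is regular on the generic fiber and at the points of $\tilde s(U)$, then $k\tau_0\leq\deg E$.
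\end{lemma}

\begin{proof}
The contraction $\sigma=\eta(\mathbf v^k)$ is a leafwise holomorphic section of $E\otimes N^k$. It is not identically zero, since $\tilde s(U)$ is Zariski dense. We have to control its growth near $X\setminus U$.

Call a function $u$ on $U$ \emph{moderate} if $\log^+|u|\in L^1(U,\omega^n)$. Sums and products of moderate functions are moderate. An element of $R$, and each of its derivatives in our finitely many charts, is bounded by a negative power of the norm of a non-zero holomorphic section of a line bundle on $X$. These functions are thus moderate.

Let $\widetilde R$ be the integral closure of $R$. It is the coordinate ring of the generic fiber of $\widetilde Z$, and we regard its elements as functions on $U$ through $\tilde s$. They are moderate, being integral over $R$. Choose $0\neq c\in R$ with $c\widetilde R\subset R$. For $b\in\widetilde R$ and $j\geq1$, the functions $c,cb,\dots,cb^j$ belong to $R$. Their Wronskian with respect to $\partial_{\bar w}$ is
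\[
1!\,2!\cdots j!\;c^{j+1}(\partial_{\bar w}b)^{j(j+1)/2}.
\]
So $|c|^{2/j}|\partial_{\bar w}b|$ is moderate for every $j$. After multiplying $c$ by a holomorphic section which clears its denominators, we may regard it as a bounded leafwise holomorphic section of a line bundle $A$ on $X$. Then $|c|^\delta|\partial_{\bar w}b|$ is moderate for every $\delta>0$.

The section $\eta$ is a finite sum of terms $b_0\,db_1\cdots db_k\otimes e$, with $b_i\in\widetilde R$ and $e$ a rational section of $E$. Moreover $\rho^{1/2}|db_i(\mathbf v)|\leq C|\partial_{\bar w}b_i|$. Hence $|c|^\delta\rho^{k/2}|\sigma|$ is moderate for every $\delta>0$. Lemma \ref{degree} now applies to $\sigma^j\otimes c$, and gives $jk\tau_0\leq j\deg E+\deg A$. Let $j\to\infty$.
\end{proof}

We use the following weak positivity theorem (see \cite[Theorem 1.1]{F}). Let $f\colon Y\to X$ be a surjective morphism of projective manifolds with connected fibers, $B$ a reduced simple normal crossing divisor on $Y$, and $\mathcal{E}=f_*\mathcal{O}_Y(K_{Y/X}+B)$. Let $A$ be ample on $X$. Then for every $a\geq1$ there is $b\geq1$ such that $({\rm Sym}^{ab}\mathcal{E})^{**}\otimes A^b$ is generated by global sections at the generic point.

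\begin{proposition}\label{line}
The generic fiber of $\widetilde Z\to X$ is the affine line over $\K$.
\end{proposition}

\begin{proof}
Take a resolution of $\widetilde Z$ which is an isomorphism over the smooth locus. Compactify it to a projective manifold $f\colon Y\to X$ by adding a simple normal crossing divisor $B$. The fibers of $f$ are connected by Proposition \ref{curve}.

Suppose that $\mathcal{E}\neq0$. For every $a$, weak positivity and multiplication of sections give a non-zero section $\eta$ of $ab(K_{Y/X}+B)+bf^*A$. It is defined over the complement of a subset of codimension at least two in $X$. Near $\tilde s(U)$, the map $f$ is a submersion and $B$ is absent. So $\eta$ extends holomorphically there. Lemma \ref{taut} gives $a\tau_0\leq\deg A$, which is false for large $a$.

Thus $\mathcal{E}=0$. Let $g$ be the genus of the generic fiber of $f$, and $\nu$ the degree of $B$ on it. We have $\nu\geq1$, since the generic fiber of $\widetilde Z$ is affine. The rank of $\mathcal{E}$ is therefore $g+\nu-1$. Hence $g=0$ and $\nu=1$.
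\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The three cases exclude each other. If $\F$ is not ergodic, then (I) holds by Proposition \ref{ergodic} (2) and (3). If $\F$ is ergodic and holomorphic, then (II) holds by Propositions \ref{ergodic} (1) and \ref{homog}.

Assume that $\F$ is not holomorphic. Then $\alpha$ is rigid and $\dim Z=n+1$. By Proposition \ref{line}, there is an isomorphism of $\widetilde Z|_{X^\circ}$ with $X^\circ\times\C$ over a Zariski open set $X^\circ$. Let $t$ be the second coordinate. The map $\widetilde Z\to W$ is a polynomial $\xi=\xi_0+t\xi_1+\dots+t^d\xi_d$ with $d\geq1$ and $\xi_d\neq0$. We shrink $X^\circ$ so that $\xi_d$ has no zeros on it. Composing with $\tilde s$ gives \eqref{HJ}. If $d=1$, then $\theta$ is a multiple of $\db t\wedge\xi_1$. In that case $\F$ would be defined by $\xi_1$ on $U\cap X^\circ$, and would be holomorphic. So $d\geq2$.

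Consider the rational section
\begin{equation}\label{top}
\eta=(dt)^{\otimes d}\otimes\xi_d
\end{equation}
of $K^d_{\widetilde Z/X}\otimes\G$. We show that it is regular at every point of $\tilde s(U)$. Take a polydisc with coordinates $(x,\zeta)$ as in Lemma \ref{branch}. For $x\in X^\circ$, the function $\zeta\mapsto t(x,\zeta)$ is holomorphic and injective. By Koebe's growth theorem,
\[
u(x,\zeta,y)=\frac{t(x,\zeta+y)-t(x,\zeta)}{\partial_\zeta t(x,\zeta)}=y+O(y^2)
\]
is bounded for small $\zeta$ and $y$, uniformly in $x\in X^\circ$. It thus extends holomorphically to all $x$, and we may use $u$ as a coordinate in place of $y$. Expand the holomorphic map $\xi(x,\zeta+y)$ in powers of $u$. The coefficient of $u^d$ is $(\partial_\zeta t)^d\xi_d$, which is therefore holomorphic with values in $\Omega_X^1$. As $\G$ is saturated, $\eta$ is regular. Lemma \ref{taut} gives $\deg\G\geq d\tau_0>0$.
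\end{proof}

\section{Obstructions to semi-positivity}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
Take $\omega$ in the class of an ample divisor $H$. Case (II) is impossible, since $\pi_1(X)$ is finite.

By a theorem of Ou \cite{O}, the tangent bundle of a projective manifold with nef anticanonical bundle is generically nef. This means that every torsion-free quotient has non-negative degree against any product of $n-1$ ample classes. The class $\alpha$ is a limit of ample $\Q$-divisor classes. So every saturated line subsheaf $\G\subset\Omega^1_X$ has $c_1(\G)\cdot\alpha\cdot H^{n-2}\leq0$, and Case (III) is impossible.

We are thus in Case (I). Choose disjoint open neighborhoods $O_1,O_2$ of the supports of the two forms. Let $I_j$ be the image of $H^2_c(O_j,\Q)$ in $H^2(X,\Q)$, and put $I=I_1\cap I_2\cap{\rm NS}(X)_\Q$. Then $\alpha\in I\otimes\R$. The cup product of any two elements of $I$ is zero, so $\dim I\leq1$ by the Hodge index theorem. This proves the first assertion.

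On a K3 surface, a non-zero nef class which is not big has numerical dimension one, so the ``only if'' part follows. Nef classes which are big or rational are semi-positive by \cite{FT}.
\end{proof}

\begin{remark}
Let $X$ be a compact K\"ahler surface, not necessarily projective, and assume that $\F$ is not holomorphic. In a chart we have
\[
e_1=(1,\varphi_z,\varphi_w),\qquad De_1=(0,-p_1,1),\qquad D^2e_1=(0,-a_1/\lambda,0).
\]
So $\Wr_{1,3}$ is a non-zero tempered section of $K_X\otimes N^3$. Lemma \ref{degree}, which does not use projectivity, gives $(K_X\cdot\alpha)\geq3\tau_0>0$. Together with \S3, this shows that on any K3 surface every semi-positive class of numerical dimension one belongs to Case (I). Hence the unique closed positive current in a non-zero rigid nef class of square zero, such as those studied in \cite{SSV, FO}, is never smooth.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:fib}]
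The fibers near the given one are contained in $U$ and are transverse to $\F$. If $\F$ is holomorphic, its holonomy identifies them biholomorphically, and $p$ is isotrivial.

Suppose that $\F$ is not holomorphic. Choose one of these fibers $X_c$ which meets $X^\circ$, and let $g\geq2$ be its genus. In the coordinates $(x,\zeta)$, the section $\eta$ of \eqref{top} is holomorphic and vanishes only over $X\setminus X^\circ$. It is therefore locally the product of a holomorphic function of $x$ and a frame. Hence the smooth section $\eta(\mathbf v^d)$ of $\G\otimes N^d$ has finitely many zeros on $X_c$, all of positive index. By transversality, $N|_{X_c}\cong T_{X_c}$ as complex line bundles. We obtain
\[
\deg(\G|_{X_c})\geq d\,(2g-2)>2g-2 .
\]
On the other hand, $\G|_{X_c}$ maps non-trivially to $\Omega^1_X|_{X_c}$, which is an extension of $K_{X_c}$ by $\mathcal{O}_{X_c}$. So its degree is at most $2g-2$. This is a contradiction.
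\end{proof}

\end{document}
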